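# Non-unique Leray–Hopf solutions of 3D incompressible viscoelasticity for every viscosity exponent below two

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Liu constructed non-unique weak solutions in $C_tH^\beta$, with $\beta>0$ small, for incompressible viscoelasticity with viscosity $(-\Delta)^\theta$, $\theta<1$. We extend the range to $\theta<2$. Our velocity lies in $C_t(H^s\cap W^{1,p})$ for any given $s<2$ and $p<\infty$, and our tensor $F\in C_tH^\beta$ is a true deformation gradient. As a consequence, every smooth nondegenerate datum is arbitrarily close to a datum with a continuum of Leray–Hopf solutions on a prescribed time interval. Every such smooth datum also has global solutions in the energy class. The restriction $p<\infty$ is sharp.

## 1. Introduction

### Setting

On $\mathbb T^3=\mathbb R^3/\mathbb Z^3$ consider

$$\mathcal N(v,F):=\partial_tv+Av+\mathbb P\operatorname{div}(v\otimes v-FF^T)=0,\tag{1}$$

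$$\partial_tF^k+\operatorname{div}(F^k\otimes v-v\otimes F^k)=0,\qquad \operatorname{div}v=\operatorname{div}F^k=0.\tag{2}$$

Here $F^1,F^2,F^3$ are the columns of $F$, and $\mathbb P$ is the Leray projector. The operator $A=\nu(-\Delta)^\theta$, with $\nu\ge0$, vanishes on constants. Up to rescaling, this includes the system of [1]. The case $\theta=1$ is classical Hookean viscoelasticity, and $\nu=0$ is neo-Hookean elastodynamics.

A *weak solution* is a distributional solution in $C_tL^2$. For a symmetric matrix field $R$, put

$$\mathcal E[v,F,R](t)=\frac12\int\big(|v|^2+|F|^2+\operatorname{tr}R\big)(t)\,dx+\int_0^t\|A^{1/2}v\|_{L^2}^2\,dt',$$

and let $\mathcal E[v,F]=\mathcal E[v,F,0]$. A weak solution is *Leray–Hopf* if $\mathcal E[v,F]$ is nonincreasing.

Matrices carry the Frobenius norm, and $Dv$ is the symmetric part of $\nabla v$. Spatial norms include a supremum in time, unless they are evaluated at a stated time or integrated in time.

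### Previous results

Chen and Liu [1], building on [2], proved for $\theta<1$ that (1)–(2) has non-unique weak solutions in $C_tH^\beta$, with $\beta>0$ small. Their solutions approximate any smooth normalized divergence-free pair in $L^\infty_tL^1_x$. They are not shown to have finite dissipation or to satisfy an energy inequality. The 2026 paper [5] lists [1] as the only earlier non-uniqueness result for Oldroyd-type models.

The closest results for related systems are the following.

- For viscous and resistive MHD, Miao and Ye [3] reach $\theta=1$ in $C_tL^2$. Li, Zeng and Zhang [4] reach and pass the Lions exponent $5/4$, in classes where the energy is only integrable in time.
- For the compressible Oldroyd system, Li, Qu, Zeng and Zhang [5] treat $1\le\theta<3/2$, again without a uniform bound on the energy.
- For Navier–Stokes ($F\equiv0$), non-uniqueness of finite-energy weak solutions holds for $\theta<5/4$ [6]. Leray–Hopf non-uniqueness is known for $\theta<1/3$ [7], and for $\theta=1$ with a force [8]. The preprints [9] address the unforced case $\theta=1$. However, $F=0$ is not a deformation gradient, and Lions' uniqueness theorem excludes such examples for $\theta\ge5/4$.

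For $\theta=1$, global solutions are known near equilibrium [10]. Global existence of weak solutions for large data is recorded as open in [11].

### New results

An *admissible datum* is a smooth pair $(v_0,F_0)$ with $\operatorname{div}v_0=\operatorname{div}F_0^k=0$ and $\det F_0\neq0$ everywhere. A *smooth motion* is a smooth solution $(u,G)$ of (2) on $[0,T]$ with admissible initial value. A *subsolution* $(u,G,R)$ is a smooth motion together with a Lipschitz symmetric field $R\ge0$ such that

$$\mathcal N(u,G)=\mathbb P\operatorname{div}R.$$

In Theorems 1–3 we fix

$$0\le\theta<2,\qquad \max(1,\theta)\le s<2,\qquad 3<p<\infty .$$

**Theorem 1 (h-principle).** There is $\beta=\beta(s,p)>0$ with the following property. For every $T,\varepsilon>0$ and every subsolution $(u,G,R)$ on $[0,T]$, there is a weak solution with

$$v\in C_t(H^s\cap W^{1,p}),\qquad F\in C_tH^\beta,\tag{3}$$

such that:

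(a) $\|v-u\|_{H^s\cap W^{1,p}}+\|F-G\|_{L^1}\le\varepsilon$, and $\|F(t)-G(t)\|_{L^2}\le(\int\operatorname{tr}R(t))^{1/2}+\varepsilon$ for all $t$.

(b) $(v,F)(t)=(u,G)(t)$ whenever $R(t,\cdot)=0$.

(c) $|\mathcal E[v,F]-\mathcal E[u,G,R]|\le\varepsilon$. If $R$ is positive definite everywhere, then $\mathcal E[v,F]=\mathcal E[u,G,R]$.

(d) There are volume-preserving homeomorphisms $X_t\in H^1$ of $\mathbb T^3$ with $\partial_tX=v\circ X$ and $F\circ X=\nabla X\,G(0)$. If $G(0)$ satisfies the compatibility conditions
$$\det F=1,\qquad \operatorname{div}(F^i\otimes F^j-F^j\otimes F^i)=0,$$
then so does $F(t)$ for every $t$.

**Theorem 2 (Leray–Hopf non-uniqueness).** Let $(v_0,F_0)$ be admissible and let $T,\varepsilon>0$. There is a continuum of distinct Leray–Hopf solutions on $[0,T]$, of class (3), which all coincide on $[0,T/2]$. Their common initial value is within $\varepsilon$ of $(v_0,F_0)$ in $H^s\times L^2$. At least two of them satisfy the energy equality $\mathcal E\equiv\mathcal E(0)$.

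**Theorem 3 (large data).** For every admissible datum and every $\varepsilon>0$, there are infinitely many weak solutions on $[0,\infty)$ with exactly that datum. They are of class (3) on bounded intervals and satisfy $\mathcal E(t)\le\mathcal E(0)+\varepsilon$ for all $t\ge0$.

The solutions in Theorems 2 and 3 have property (d), with $G(0)=F_0$.

**Theorem 4 (sharpness).** For any $\theta\ge0$, a weak solution with $Dv\in L^1_tL^\infty_x$ satisfies the energy equality. If it starts from $(0,\mathrm{Id})$, it stays there. Hence Theorems 1 and 3 are false for $p=\infty$, and also for $s>5/2$.

**Comparison with [1].** Define

$$\mathcal Rf=\nabla\Delta^{-1}f+(\nabla\Delta^{-1}f)^T-(\operatorname{div}\Delta^{-1}f)\,\mathrm{Id},$$

so that $\operatorname{div}\mathcal Rf=f-\int f$. Every smooth motion with $\int u=0$ becomes a subsolution with $R=E+|E|\mathrm{Id}$, where $E=\mathcal R\mathcal N(u,G)$. For example, take

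$$u=\zeta'(t)\sin(2\pi x_2)e_1,\qquad G=\mathrm{Id}+2\pi\zeta(t)\cos(2\pi x_2)\,e_1\otimes e_2,\qquad 0\ne\zeta\in C_c^\infty(0,T).$$

Theorem 1 then gives nontrivial solutions equal to $(0,\mathrm{Id})$ near $t=0$ and $t=T$. This extends [1, Theorem 1.1] from $\theta<1$ to $\theta<2$, with almost two more derivatives on $v$.

Unlike [1, Theorem 1.2], we require the approximated pair to be nondegenerate and to satisfy (2). Equation (2) is necessary in our stronger topology, since it passes to the limit under (a).

We do not settle the range $2\le\theta\le5/2$. We also do not prove existence with $\varepsilon=0$ for every datum in Theorem 3.

### Method and credit

We create elastic stress in material tubes of radius $r$. A hyperbolic flow in each cross-section amplifies $F$ exponentially, and a shear then turns the amplified field along the tube. This produces a mean stress of order one from a velocity of size only about $r\log(1/r)$.

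Solving the transport equation exactly by composing with volume-preserving maps follows work on ideal MHD [12]. The tubes are modelled on Mikado flows and their concentrated versions [13]. Exponential stretching at small Sobolev cost underlies the loss-of-regularity examples of [14]. Deducing admissible non-uniqueness from strict subsolutions follows [15].

For large data we add a friction whose stress is small in $L^1$ and whose dissipation controls $\|Dv\|_{L^\infty}$. The compactness argument there adapts the weak–strong uniqueness argument of [16].

## 2. Realizing a stress

Fix $T$ and a smooth invertible matrix field $G_0$ with divergence-free columns. A *deformation* is a smooth family $X_t$ of volume-preserving diffeomorphisms of $\mathbb R^3$ with $X_t-\mathrm{id}$ periodic. Inverses and compositions are taken at fixed time. A deformation defines the smooth motion

$$v=\partial_tX\circ X^{-1},\qquad F=(\nabla X\,G_0)\circ X^{-1}.\tag{4}$$

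Put $[X]=\|X-\mathrm{id}\|_{C^5}+\|X^{-1}-\mathrm{id}\|_{C^5}$. These norms and the Lipschitz norm are taken in space-time and include the supremum norm.

**Proposition 5.** There are $b=b(s,p)$ and $\Lambda_*=\Lambda_*(s,p,\theta,\nu,T,G_0)$ such that the following holds for integers $\Lambda\ge\Lambda_*$. Let $X$ be a deformation and $R\ge0$ a symmetric field with $[X]+\|R\|_{\rm Lip}\le\Lambda$. One can assign to $(X,R)$ a deformation $X'$, with motion $(v',F')$, and a symmetric field $E$, such that:

(i) $\mathcal N(v',F')=\mathcal N(v,F)+\mathbb P\operatorname{div}(E-R)$.

(ii) Each of
$$\|E\|_{L^1},\quad \|v'-v\|_{H^s\cap W^{1,p}},\quad \|F'-F\|_{L^1},\quad \|(X')^{\pm1}-X^{\pm1}\|_{L^\infty},\quad |\mathcal E[v',F']-\mathcal E[v,F,R]|$$
is at most $\Lambda^{-2}$. Also $\|F'(t)-F(t)\|_{L^2}^2\le\int\operatorname{tr}R(t)+\Lambda^{-2}$.

(iii) $[X']+\|E\|_{\rm Lip}\le\Lambda^b$.

(iv) If $R(t_0,\cdot)=0$, then $X'=X$ for $t$ near $t_0$, and $E(t_0,\cdot)=0$.

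(v) For fixed $\Lambda$ and $t_0>0$, the restriction of $(X',E)$ to $[0,t_0]$ depends only on the restriction of $(X,R)$ to $[0,t_0]$.

**Proof.** We choose parameters $\mu,h^{-1},N,L,r^{-1}$, in this order, as large integer powers of $\Lambda$. The first four exponents are absolute constants. The last parameter is $r=\Lambda^{-B}$, with $B=B(s,p)$.

In this proof, $f\lesssim g$ and $f=O(g)$ mean $|f|\le\Lambda^Cg$, where $C$ is absolute and, in particular, **independent of $B$**. Multiplicative constants that depend on the fixed data are absorbed by enlarging $\Lambda_*$.

### Step 1. Rank-one approximation

The field $S=(\nabla X)^{-1}(R\circ X)(\nabla X)^{-T}$ is positive semidefinite, and $\|S\|_{\rm Lip}\le\Lambda^{C_0}$ with $C_0$ absolute. Given $\mu$, choose $h$ so that

$$10h\Lambda^{C_0}<\mu^{-2}.\tag{5}$$

Fix $\chi\in C_c^\infty(-1,1)$ with $\sum_{k\in\mathbb Z}\chi^2(\cdot-k)=1$. For $i=(i_0,i')$, with $0\le i_0\le\lceil T/h\rceil$ and $i'\in\{0,\dots,h^{-1}-1\}^3$, let $\chi_i$ be the spatial periodization of
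$$\chi(t/h-i_0)\prod_{l=1}^3\chi(y_l/h-i'_l).$$
Then $\sum_i\chi_i^2=1$.

Sample $S$ slightly in the past: put $t_i=\max\{0,(i_0-2)h\}$ and $S_i=S(t_i,hi')$. Let $P_i$ be the integer matrix obtained by rounding the entries of $\mu S_i^{1/2}$ toward zero. For large $\mu$ we have $|P_i|\le\mu^2$ and

$$\Big|S-\mu^{-2}\sum_i\chi_i^2P_iP_i^T\Big|\le C\Lambda^{C_0}/\mu .$$

Let $\mathcal J$ be the set of all triples $j=(i,k,\xi)$ with $k\in\{1,2,3\}$, $\xi\in\mathbb Z^3$ and $0<|\xi|\le\mu^2$. Call $j$ *active* if $\xi$ is the $k$-th column of $P_i$. All sums over $j$ below run over active indices.

For each $j\in\mathcal J$, fix an orthonormal frame $e_1,e_2,e_3=\xi/|\xi|$ and put $a_j=|\xi|\chi_i/\mu$. In a term indexed by $j$, the symbol $\partial_z$ means $e_3\cdot\nabla$. Define $\bar R$ by

$$\bar R\circ X=\sum_ja_j^2\,\partial_zX\otimes\partial_zX .$$

We fix $\mu$ so large that

$$\|\bar R-R\|_{L^\infty}\le\Lambda^{-3}.\tag{6}$$

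### Step 2. Disjoint tubes

Choose points $q_j\in\mathbb T^3$ successively for all $j\in\mathcal J$, as follows. For each earlier index $j'$, take a nonzero integer vector $n$ orthogonal to $\xi$ and $\xi'$, with $|n|\le\mu^4$. Require

$$\operatorname{dist}\big(n\cdot(q_j-q_{j'}),\mathbb Z\big)\ge(4|\mathcal J|)^{-1}.$$

Each requirement excludes a set of measure $(2|\mathcal J|)^{-1}$, so the choice is possible. It does not depend on $(X,R)$.

Let $\Gamma_j=N^{-1}(q_j+\mathbb R\xi+\mathbb Z^3)$. Distinct lines within one $\Gamma_j$ are at least $(N|\xi|)^{-1}$ apart. Hence any two distinct lines in $\bigcup_j\Gamma_j$ are at least $(4|\mathcal J|\mu^4N)^{-1}$ apart. The length $\ell_j$ of $\Gamma_j$ in $\mathbb T^3$ satisfies $1\le\ell_j\le N^2\mu^2$.

For large $B$, the tubes of radius $2r$ around these lines are disjoint. Let $\Omega$ be the union of the active tubes, so that $|\Omega|\lesssim r^2$. On each tube we use coordinates

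$$y=y_*+r\eta_1e_1+r\eta_2e_2+ze_3,\qquad|\eta|<2,$$

with $y_*$ on the axis. On the tubes of $\Gamma_j$, the function $\eta(y)$ is $N^{-1}\mathbb Z^3$-periodic.

### Step 3. Stretching the cross-sections

Fix a smooth divergence-free planar field $f$, compactly supported in the open unit disc, with $f(\eta)=(\eta_1,-\eta_2)$ on $[-\frac12,\frac12]^2$. Let $m_\tau$ be its flow, and put

$$I(\tau)=\int_{\mathbb R^2}|\nabla m_\tau-\mathrm{Id}|^2\,d\eta .$$

On the rectangle $|\eta_1|<e^{-\tau}/2$, $|\eta_2|<1/2$, we have $\nabla m_\tau=\operatorname{diag}(e^\tau,e^{-\tau})$. Therefore $I(\tau)\ge e^{-\tau}(e^\tau-1)^2\ge e^\tau-2$.

Let $K$ be the first positive time with $I(K)=(Lr)^{-2}$. Then $e^K\le r^{-2}$, so

$$K\le2B\log\Lambda\le\Lambda.\tag{7}$$

By Gronwall's inequality, the derivatives of $m_\tau(\eta)$ in $(\tau,\eta)$ of orders one to five are at most $r^{-C}$ for $|\tau|\le K$. One row of $\nabla m_K-\mathrm{Id}$ contributes at least half of $I(K)$. After interchanging the two planar coordinates if necessary, we may assume it is the first row.

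Fix $\tilde\chi\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$, and put $\tau_j(t)=K\tilde\chi(t/h-i_0)$. Define a deformation $M$ by
$$(\eta,z)\mapsto(m_{\tau_j(t)}(\eta),z)$$
on active tubes, and by the identity elsewhere. The matrix $W=(\nabla M)\circ M^{-1}-\mathrm{Id}$ is supported where $|\eta|<1$, and

$$\|W\|_{L^2}^2\le\sum_j\ell_jr^2I(K)\le|\mathcal J|N^2\mu^2L^{-2}.\tag{8}$$

Let $W_j$ be the value of $W$ on the tubes of $\Gamma_j$ when $\tau_j=K$, extended by zero. Put $n_j=L_jW_j^Te_1$, where $L_j>0$ is chosen so that $\int_{\mathbb T^3}|n_j|^2=1$. By the choice of the first row, $L_j\le\sqrt2L$. The field $n_j$ is smooth, time-independent and $N^{-1}\mathbb Z^3$-periodic, and $\partial_zn_j=0$.

Define

$$Q_j=\int_{\mathbb T^3} n_j\otimes n_j,\qquad \Theta=G_0G_0^T,\qquad c_j=a_j\,(Q_j:\Theta)^{-1/2}.$$

Since $Q_j\ge0$ has trace one, $Q_j:\Theta$ is bounded below by the least eigenvalue of $\Theta$. Thus $c_j$ and its derivatives up to order seven are bounded by a power of $\Lambda$ that is **independent of $N,L,r$**.

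### Step 4. Shearing along the tubes

Fix $\vartheta\in C_c^\infty(\{|\eta|<2\})$ with $\vartheta=\eta_1^2/2$ for $|\eta|\le1$. On an active tube put

$$g=L_jc_j\vartheta(\eta),\qquad U=r\,\partial_{\eta_1}g\;e_3-r^2\,\partial_zg\;e_1,$$

and set $U=0$ elsewhere. The field $U$ is periodic, divergence-free and of mean zero. Let $\Phi_t$ be the time-one map of $U(t,\cdot)$, with $t$ frozen.

In the coordinates $(\eta,z)$, the field $U$ is $r(-\partial_zg,0,\partial_{\eta_1}g)$, which is $O(r)$ in $C^6_{t,\eta,z}$. The integral equation for its flow shows that the coordinate expression $\hat\Phi$ satisfies

$$\hat\Phi^{\pm1}=(\eta,z)\pm r(-\partial_zg,0,\partial_{\eta_1}g)+O(r^2)\quad\text{in }C^5_{t,\eta,z}.\tag{9}$$

In particular, $\Phi(y)-y=r\,\partial_{\eta_1}g\,e_3+O(r^2)$ in the same norm. Since $\nabla_\eta c_j=O(r)$, we obtain $\nabla\Phi=\mathrm{Id}+L_jc_j\,e_3\otimes e_1+O(r)$ where $|\eta|<1$.

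Set

$$Y=X\circ\Phi,\qquad X'=Y\circ M .$$

On active tubes we have

$$|\nabla Y|\lesssim1,\qquad|\partial_z^k(Y-X)|\lesssim r\quad(k=0,1,2),\tag{10}$$

$$\nabla Y=\nabla X+L_jc_j\,\partial_zY\otimes e_1+O(r)\quad\text{where }|\eta|<1.\tag{11}$$

Both $M$ and $\Phi$ move points by $O(r)$. Hence $|(X')^{\pm1}-X^{\pm1}|\lesssim r$.

### Step 5. The velocity

Let $\phi=\Phi\circ M$ and $\omega=\partial_t\phi\circ\phi^{-1}$. Then

$$w:=v'-v=(\nabla X\,\omega)\circ X^{-1}.$$

Both $\Phi_t$ and $M_t$ are flow maps of divergence-free fields with mean zero. Hence $\int(\phi-\mathrm{id})=0$, and differentiating in time gives $\int\omega=0$. As $\operatorname{div}\omega=0$,
$$\int w=\int\omega+\int\nabla(X-\mathrm{id})\,\omega=0 .$$

In the coordinates $(\eta,z)$, the field $\omega$ is

$$\big(\partial_t\hat\Phi+\tau_j'\,\nabla_\eta\hat\Phi\,f\big)\circ\hat\Phi^{-1}.$$

The key point is that the large derivatives of $m_\tau$ do not occur in this formula. By (7) and (9), its $\eta$-components are $O(1)$ and its $z$-component is $O(r)$, in $C^4_{t,\eta,z}$. Passing to Euclidean components multiplies the $\eta$-components by $r$. Therefore

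$$|\nabla_{t,x}^kw|\lesssim r^{1-k}\quad(0\le k\le4),\qquad|\operatorname{supp}w(t)|\lesssim r^2 .$$

Interpolating between $L^2$ and $H^2$ for the first bound, we get

$$\|w\|_{H^s}\lesssim r^{2-s},\qquad\|w\|_{W^{1,p}}\lesssim r^{2/p},\qquad\|\partial_tw\|_{L^1}\lesssim r^2.\tag{12}$$

The symbols of $\mathcal R$ and $\mathcal RA$ are smooth away from zero and homogeneous of degrees $-1$ and $2\theta-1\le 2s-1<3$. A Littlewood–Paley decomposition shows that $\mathcal R$ is bounded on $L^1$ and $L^\infty$, that its adjoint maps $L^\infty$ to $C^{1/2}$, and that $\mathcal RA$ maps $C^3$ to $C^0$. Since $\|w\|_{L^1}\lesssim r^3$ and $\|\nabla^3w\|_{L^1}\lesssim1$, it also gives

$$\|\mathcal RAw\|_{L^1}\lesssim\sum_{k\ge0}2^{k(2s-1)}\min\{r^3,2^{-3k}\}\lesssim r^{4-2s}.\tag{13}$$

### Step 6. The elastic stress

By (4),
$$F'\circ Y=\nabla Y\,(\mathrm{Id}+W)\,(G_0\circ M^{-1}).$$
Where $c_j\ne0$ we have $\tau_j=K$, and so $L_jW^Te_1=n_j$ on the tubes of $\Gamma_j$. Using (10), (11) and $G_0\circ M^{-1}=G_0+O(r)$, we obtain

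$$(F'-F)\circ Y=V+Z,\qquad V=\sum_jc_j\,\partial_zY\otimes G_0^Tn_j,$$

where

$$|Z|\le\big(|\nabla X||G_0|+O(r)\big)|W|+O(1)\,\mathbf 1_\Omega .$$

For small $r$, the norm $\|V\|_{L^2}$ is bounded by a power of $\Lambda$ that is independent of $N,L,r$. By (8),
$$\|Z\|_{L^2}\le\Lambda^2|\mathcal J|^{1/2}N\mu L^{-1}+O(r).$$

Put $\Sigma=(VV^T)\circ Y^{-1}$. Given $N$, we can therefore fix $L$ so that, for small $r$,

$$\|(F'-F)(F'-F)^T-\Sigma\|_{L^1}\le\|Z\|_{L^2}\big(2\|V\|_{L^2}+\|Z\|_{L^2}\big)\le\Lambda^{-3}.\tag{14}$$

The increment $F'-F$ is $O(1)$ in $L^2$ and is supported in a set of measure $O(r^2)$. Hence

$$\|F'-F\|_{L^1}\lesssim r,\qquad\|F'F'^T-FF^T-\Sigma\|_{L^1}\le\Lambda^{-3}+O(r).\tag{15}$$

### Step 7. Averaging

The tubes are disjoint, so
$$VV^T=\sum_jc_j^2\,(\Theta:n_j\otimes n_j)\,\partial_zY\otimes\partial_zY .$$
Let $\psi$ be a smooth periodic vector field. Change variables and integrate by parts, using $\partial_zn_j=0$. With summation over the matrix indices $k,l$,

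$$\int\Sigma:\nabla\psi=-\sum_j\int(n_j\otimes n_j)_{kl}\;\partial_z\big(c_j^2\Theta_{kl}\,\partial_zY\big)\cdot(\psi\circ Y).$$

Since $a_j^2=c_j^2\,Q_j:\Theta$, we also have

$$\int\bar R:\nabla\psi=-\sum_j\int(Q_j)_{kl}\;\partial_z\big(c_j^2\Theta_{kl}\,\partial_zX\big)\cdot(\psi\circ X).$$

By (10) and $\int|n_j|^2=1$, replacing $Y$ by $X$ in the first formula costs $O(r^{1/2})\|\psi\|_{C^{1/2}}$.

The field $n_j\otimes n_j-Q_j$ has $L^1$ norm at most $2$, and it has mean zero on each period cube of side $1/N$. Thus, for every scalar function $\varphi$,

$$\Big|\int(n_j\otimes n_j-Q_j)\,\varphi\Big|\le3N^{-1/2}\|\varphi\|_{C^{1/2}}.$$

It follows that

$$\Big|\int(\Sigma-\bar R):\nabla\psi\Big|\le\big(\Lambda^{C_1}N^{-1/2}+O(r^{1/2})\big)\|\psi\|_{C^{1/2}},$$

where $C_1$ is independent of $N,L,r$. The same argument, without the integration by parts, bounds $\int\operatorname{tr}(\Sigma-\bar R)$.

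Now use duality and the bound $\mathcal R^*:L^\infty\to C^{1/2}$. We can fix $N$, independently of $L$ and $r$, so that

$$\|\mathcal R\operatorname{div}(\Sigma-\bar R)\|_{L^1}+\sup_t\Big|\int\operatorname{tr}(\Sigma-\bar R)\Big|\le\Lambda^{-3}+O(r^{1/2}).\tag{16}$$

### Step 8. Conclusion

Define

$$\begin{aligned}E={}&\mathcal R(\partial_tw+Aw)+(v'\otimes v'-v\otimes v)-(F'F'^T-FF^T-\Sigma)\\&-\mathcal R\operatorname{div}(\Sigma-\bar R)+(R-\bar R).\end{aligned}$$

Since $w$ is divergence-free with mean zero, (i) holds.

Let $\gamma=\min\{\frac12,\,2-s,\,\frac2p\}$. By (6) and (12)–(16), every error in (ii) is at most $C\Lambda^{-3}+O(r^\gamma)$. For the dissipation term in $\mathcal E$ we use $\theta\le s$. For the elastic energy and for $\|F'-F\|_{L^2}^2$ we take traces in (15) and (14). Choosing $B=B(s,p)$ large proves (ii).

The chain rule gives $[X']\le r^{-C}$. It gives the same bound for $w$ in $C^4$, and for $F',\Sigma,\bar R$ in $C^2$. With the mapping properties of $\mathcal R$ and $\mathcal RA$, this yields $\|E\|_{\rm Lip}\le r^{-C}$, which proves (iii).

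Suppose $R(t_0,\cdot)=0$ and $|i_0h-t_0|\le3h$. Then $|t_i-t_0|\le5h$, so (5) gives $|S_i|<\mu^{-2}$ and hence $P_i=0$. For $|t-t_0|<h$ we therefore have $M=\Phi=\mathrm{id}$, $\Sigma=\bar R=0$ and $E=R$. This proves (iv).

Finally, an index $i$ affects the construction at time $t$ only if $t>(i_0-2)h$, and then $t_i\le t$. The parameters, lines and frames do not depend on $(X,R)$. This proves (v). ∎

## 3. Proof of Theorem 1

Let $G_0=G(0)$, let $X_0$ be the flow of $u$, and let $R_0=R$. In this section subscripts count iterations. Formula (4) applied to $X_0$ returns $(u,G)$.

Put $\kappa=1$ if $R$ is positive definite everywhere, and $\kappa=0$ otherwise. Let $\Lambda_{q+1}=\Lambda_q^a$, where $a=a(s,p)$ is a large integer. We construct deformations $X_q$ and subsolutions $(v_q,F_q,R_q)$ with

$$[X_q]+\|R_q\|_{\rm Lip}\le\Lambda_q/2,\qquad R_q\ge\kappa\Lambda_q^{-1}\mathrm{Id}.\tag{17}$$

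This holds for $q=0$ if $\Lambda_0$ is large.

Apply Proposition 5 to $X_q$ and $R_q-\kappa\Lambda_q^{-1}\mathrm{Id}$, with $\Lambda=\Lambda_q$. This gives $X_{q+1}$ and $E$. Define

$$R_{q+1}=E+\big(|E|+\kappa c(t)\big)\mathrm{Id},$$

where

$$\tfrac32c=\mathcal E[v_q,F_q,R_q]-\mathcal E\big[v_{q+1},F_{q+1},E+|E|\mathrm{Id}\big].$$

We have $E+|E|\mathrm{Id}\ge0$, and its trace is at most $5|E|$. If $\kappa=1$, then (ii) gives $|c-\Lambda_q^{-1}|\le3\Lambda_q^{-2}$. This proves the second part of (17) at level $q+1$. By (iii), $[X_{q+1}]+\|R_{q+1}\|_{\rm Lip}\le\Lambda_q^{Cb}$ with $C$ absolute, so the first part holds when $a>Cb$.

Since $\mathbb P\operatorname{div}(\varphi\,\mathrm{Id})=0$ for scalar $\varphi$, property (i) shows that the new triple is a subsolution. Moreover,

$$\int\operatorname{tr}R_{q+1}\le4\Lambda_q^{-1}.$$

The function $\mathcal E[v_q,F_q,R_q]$ is unchanged by this step if $\kappa=1$. It changes by at most $4\Lambda_q^{-2}$ if $\kappa=0$.

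By (ii), the sequence $v_q$ converges in $C_t(H^s\cap W^{1,p})$. By (ii) and (17),

$$\|F_{q+2}-F_{q+1}\|_{L^2}\le3\Lambda_q^{-1/2},\qquad\|F_{q+2}-F_{q+1}\|_{H^1}\le\Lambda_{q+2}^3=\Lambda_q^{3a^2}.$$

By interpolation, $F_q$ converges in $C_tH^\beta$ for $\beta=1/(12a^2)$. Since $R_q\to0$ in $C_tL^1$, the limit $(v,F)$ is a weak solution.

Summing the estimates gives (a) and (c) when $\Lambda_0$ is large. If $R$ vanishes at some time, then $\kappa=0$, and (b) follows from (iv) by induction.

For (d), the maps $X_q^{\pm1}$ converge uniformly. Their limits $X^{\pm1}$ are mutually inverse, continuous and volume-preserving. At each time,
$$\nabla X_q=(F_q\circ X_q)G_0^{-1}\longrightarrow(F\circ X)G_0^{-1}\quad\text{in }L^2,$$
as one sees by approximating $F$ by continuous functions. Also $\partial_tX_q=v_q\circ X_q\to v\circ X$ uniformly.

Push-forward by a volume-preserving diffeomorphism preserves determinants and Lie brackets. So if $G_0$ satisfies the compatibility conditions, then each $F_q(t)$ does. Both conditions pass to strong $L^2$ limits. ∎

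**Causality.** Consider a family of subsolutions with the same $G(0)$, for which (17) holds at $q=0$ with $\kappa=1$ and a common large $\Lambda_0$. The value $c(t)$ depends only on times up to $t$. By (v), *subsolutions in this family that agree on $[0,t_0]$ produce solutions that agree on $[0,t_0]$.*

## 4. Energy balance and proof of Theorem 4

**Lemma 6.** Let $(v,F)$ be weakly continuous from $[0,T]$ to $L^2$, satisfy (2), and have $Dv\in L^1_tL^\infty_x$. Put $\sigma=FF^T-v\otimes v$. Suppose $0\le g\in L^\infty(0,T)$ and

$$\left|\Big[\int v\cdot\psi\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int\big(v\cdot A\psi+\sigma:D\psi\big)\right|\le\|D\psi\|_{L^\infty}\int_{t_1}^{t_2}g\tag{18}$$

for all $t_1<t_2$ and all smooth divergence-free $\psi=\psi(x)$. Then

$$\big|\mathcal E[v,F](t)-\mathcal E[v,F](0)\big|\le\int_0^tg\,\|Dv\|_{L^\infty}.$$

**Proof.** For divergence-free fields, $\|\nabla v\|_{L^2}=\sqrt2\|Dv\|_{L^2}$. So $v\in L^1_tH^1$, and (2) reads $(\partial_t+v\cdot\nabla)F=\nabla v\,F\in L^1_{t,x}$.

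The commutator lemma [17, Lemma II.1] states that, for $v\in L^1_tH^1$ and $F\in L^\infty_tL^2$, spatial mollifications satisfy $v\cdot\nabla F_\delta-(v\cdot\nabla F)_\delta\to0$ in $L^1_{t,x}$. Apply the chain rule to $F_\delta$ with the function $b_k(F)=k^2(\sqrt{1+|F|^2/k^2}-1)$, whose gradient is bounded. Letting $\delta\to0$ gives

$$\Big[\int b_k(F)\Big]_0^t=\int_0^t\!\!\int\frac{Dv:FF^T}{\sqrt{1+|F|^2/k^2}}.$$

Dominated convergence as $k\to\infty$ yields

$$\Big[\tfrac12\int|F|^2\Big]_0^t=\int_0^t\!\!\int Dv:FF^T.\tag{19}$$

By (18), the Fourier coefficients of $v$ are Lipschitz in time. For almost every $t$, the differentiated form of (18) holds for all divergence-free trigonometric polynomials. Take $\psi=\mathcal F_n^2v(t)$, where $\mathcal F_n$ is the Fejér mean, which is a contraction on $L^\infty$. Then

$$\left|\Big[\tfrac12\int|\mathcal F_nv|^2\Big]_0^t+\int_0^t\|A^{1/2}\mathcal F_nv\|_{L^2}^2+\int_0^t\!\!\int\sigma:\mathcal F_n^2Dv\right|\le\int_0^tg\,\|Dv\|_{L^\infty}.$$

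Let $n\to\infty$, using monotone convergence for the dissipation and dominated convergence in time for the stress. We have $\int v\otimes v:Dv=0$ whenever $v(t)\in H^1$. Combining the limit with (19) proves the lemma. ∎

**Proof of Theorem 4.** Apply Lemma 6 with $g=0$. If the datum is $(0,\mathrm{Id})$, then $\int F(t)=\mathrm{Id}$ for all $t$. Therefore
$$\int\big(|v|^2+|F-\mathrm{Id}|^2\big)=\int\big(|v|^2+|F|^2\big)-3\le0.$$
The final assertion follows from $H^s\subset W^{1,\infty}$ for $s>5/2$. ∎

## 5. Approximate solutions for large data

**Lemma 7.** Let $(v_0,F_0)$ be admissible, let $\mathcal E_0=\frac12\int(|v_0|^2+|F_0|^2)$, and let $T,\rho>0$. There are a smooth motion $(u,G)$ on $[0,T]$ with this datum and a smooth symmetric field $E$ such that

$$\mathcal N(u,G)=\mathbb P\operatorname{div}E,\qquad\|E\|_{L^1}\le\rho,\qquad E(0)=E(T)=0,\qquad\mathcal E[u,G]\le\mathcal E_0+\rho.$$

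**Proof.** It suffices to obtain these bounds with $C\rho$ in place of $\rho$, where $C$ is absolute.

*Step 1. A regularized system with friction.* Let $J_n=(1-\Delta/n)^{-2}$. This operator is convolution with a probability density, and $J_n\to1$ strongly on $L^1$ and $L^2$. For a symmetric field $D$, put

$$\Pi_n(D)=\rho\Big(n^{-2n}+\int|D|^{2n}\Big)^{\frac1{2n}-1}|D|^{2n-2}D .$$

Hölder's inequality and a direct computation give

$$\|\Pi_n(D)\|_{L^1}\le\rho,\qquad\int\Pi_n(D):D\ge\rho\big(\|D\|_{L^{2n}}-\tfrac1n\big)_+.\tag{20}$$

We solve

$$\partial_tw_n+Aw_n=J_n\mathbb P\operatorname{div}\big(\sigma_n+\Pi_n(Du_n)\big),\qquad w_n(0)=J_n^{-1}v_0.\tag{21}$$

Here $u_n=J_nw_n$, the pair $(u_n,G_n)$ solves (2) with $G_n(0)=F_0$, and $\sigma_n=G_nG_n^T-u_n\otimes u_n$.

Fix $n$. A bound on $w_n$ in $C_tL^2$ bounds $u_n$ in $C_tH^4\subset C_tC^2$, and hence bounds $G_n$ in $C_tC^1$. The right side of (21) is then a locally Lipschitz map of $C_tL^2$ to itself. Duhamel's formula and the contraction principle give a local solution, which continues while $\|w_n(t)\|_{L^2}$ stays bounded.

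If $w_n\in C_tH^k$, transport estimates give $G_n\in C_tH^{k+3}$, and so $w_n\in C_tH^{k+6}$. Thus the solution is smooth.

With $e_n(t)=\frac12\int(|w_n|^2+|G_n|^2)$, we have

$$e_n(t)+\int_0^t\|A^{1/2}w_n\|_{L^2}^2+\int_0^t\!\!\int\Pi_n(Du_n):Du_n=e_n(0)\longrightarrow\mathcal E_0.\tag{22}$$

So the solution exists on $[0,T]$, the function $e_n$ is nonincreasing, and $\mathcal E[u_n,G_n]\le e_n(0)$. Applying $J_n$ to (21) gives

$$\mathcal N(u_n,G_n)=\mathbb P\operatorname{div}E_n,\qquad E_n=(J_n^2-1)\sigma_n+J_n^2\Pi_n(Du_n).\tag{23}$$

*Step 2. Strong compactness.* The time derivatives of $w_n$ and $G_n$ are bounded in $H^{-4}$. Along a subsequence, $(w_n,G_n)\to(v,F)$ weakly in $L^2$, uniformly in time. The fields $u_n$ converge to $v$ in the same sense, and hence in $C_tH^{-1}$.

By (20) and (22), $u_n$ is bounded in $L^1_tH^1$. The inequality $\|\cdot\|_{L^2}^2\le\|\cdot\|_{H^{-1}}\|\cdot\|_{H^1}$ then gives $u_n\to v$ in $L^2_{t,x}$. Therefore $(v,F)$ satisfies (2).

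Define the bounded measurable function

$$d(t)=\limsup_n\tfrac12\int\big(|w_n-v|^2+|G_n-F|^2\big)(t)=\limsup_ne_n(t)-\tfrac12\int\big(|v|^2+|F|^2\big)(t).$$

For every $t$ we have $\|Dv(t)\|_{L^\infty}\le\liminf_n\|Du_n(t)\|_{L^{2n}}$. Thus (20), (22) and Fatou's lemma give

$$d(t)+\mathcal E[v,F](t)+\rho\int_0^t\|Dv\|_{L^\infty}\le\mathcal E_0.\tag{24}$$

In particular, $Dv\in L^1_tL^\infty_x$.

Let $\sigma=FF^T-v\otimes v$. At each time, $\sigma_n-\sigma$ equals
$$(G_n-F)(G_n-F)^T-(u_n-v)\otimes(u_n-v)$$
plus terms that tend weakly to zero in $L^1$. Also $\|u_n(t)-v(t)\|_{L^2}\le\|w_n(t)-v(t)\|_{L^2}+o(1)$. Testing (21) and applying the reverse Fatou lemma therefore gives (18) with $g=\rho+2d$. By Lemma 6,

$$\mathcal E_0\le\mathcal E[v,F](t)+\int_0^t(\rho+2d)\|Dv\|_{L^\infty}.\tag{25}$$

Combining (24) and (25) gives $d(t)\le2\int_0^td\,\|Dv\|_{L^\infty}$. By Gronwall's inequality, $d\equiv0$.

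Both (24) and (25) are now equalities, so $\frac12\int(|v|^2+|F|^2)$ is continuous in time. The monotone functions $e_n$ converge pointwise to this continuous function, and hence uniformly. Together with the uniform weak convergence, this gives $(w_n,G_n)\to(v,F)$ in $C_tL^2$.

It follows that $\sigma_n\to\sigma$ in $C_tL^1$, and so $(J_n^2-1)\sigma_n\to0$ in $C_tL^1$. By (20) and (23), $\|E_n\|_{L^1}\le2\rho$ for large $n$. Fix such an $n$ with $e_n(0)\le\mathcal E_0+\rho$, and drop the index.

*Step 3. The endpoints.* Let $t_0\in\{0,T\}$, and let $\Psi_\lambda$ be the flow of $\psi=\mathbb P\operatorname{div}E(t_0)$. Fix $\zeta\in C_c^\infty(-1,1)$ equal to $t^2/2$ near $0$, and put $\lambda(t)=-\delta^2\zeta((t-t_0)/\delta)$.

Replace the flow $X_t$ of $u$ by $\Psi_{\lambda(t)}\circ X_t$. The new motion is
$$u^\delta=\lambda'\psi+(\Psi_\lambda)_*u,\qquad G^\delta=(\Psi_\lambda)_*G,$$
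where the push-forward acts on each column. It has the same datum and the same mean velocity. It converges to $(u,G)$ in $C_tC^k_x$ for every $k$ as $\delta\to0$. Moreover,

$$\mathcal N(u^\delta,G^\delta)=\mathcal N(u,G)+\lambda''\psi+f_\delta .$$

The field $f_\delta$ is divergence-free, has mean zero, and tends to zero uniformly. It vanishes at $t=t_0$ and for $|t-t_0|\ge\delta$.

The new stress $E+\lambda''E(t_0)+\mathcal Rf_\delta$ vanishes at $t_0$, because $\lambda''(t_0)=-1$. Its $L^1$ norm is at most $C\rho$ for small $\delta$. Performing this correction at both endpoints finishes the proof. ∎

## 6. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** Take $(u,G,E)$ from Lemma 7. Let $\tilde u=u+\alpha\zeta(t)\psi(x)$. Here $\psi\ne0$ is smooth, divergence-free and of mean zero, and $\zeta\not\equiv0$ is smooth on $[0,T]$ and vanishes on $[0,T/2]$. Let $(\tilde u,\tilde G)$ solve (2) with $\tilde G(0)=F_0$, and put

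$$\tilde E=E+\mathcal R\big(\mathcal N(\tilde u,\tilde G)-\mathcal N(u,G)\big).$$

The two triples agree on $[0,T/2]$. For small $\alpha>0$, both have stress at most $2\rho$ in $L^1$ and energy at most $\mathcal E_0+2\rho$.

For $\lambda\in[0,1]$, define the nonincreasing profile

$$e_\lambda(t)=\mathcal E_0+10\rho-\lambda\rho\,(t-T/2)_+/T .$$

Put $R_\lambda=E+(|E|+c_\lambda(t))\mathrm{Id}$, where $c_\lambda$ is determined by $\mathcal E[u,G,R_\lambda]=e_\lambda$. Then $\frac32c_\lambda\ge9\rho-2\rho-5\rho$, so $R_\lambda\ge\rho\,\mathrm{Id}$. Define $\tilde R_0$ in the same way from $(\tilde u,\tilde G,\tilde E)$ and $e_0$.

These subsolutions agree on $[0,T/2]$ and satisfy uniform bounds. Apply Theorem 1 to all of them, with a common $\Lambda_0$ and a tolerance $\varepsilon'<\frac12\|u-\tilde u\|_{H^s}$. By causality, the resulting solutions agree on $[0,T/2]$.

By (c), the solution obtained from $R_\lambda$ has $\mathcal E=e_\lambda$. These solutions are therefore Leray–Hopf and pairwise distinct. The solutions obtained from $R_0$ and $\tilde R_0$ satisfy the energy equality, and they differ by (a).

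Finally, $\int\operatorname{tr}R_\lambda(0)=20\rho$. By (a), the common datum is within $\sqrt{20\rho}+2\varepsilon'$ of $(v_0,F_0)$. Take $\rho$ and $\varepsilon'$ small. ∎

**Proof of Theorem 3.** Apply Lemma 7 on $[0,1]$ and put $R=E+|E|\mathrm{Id}$. Then $R(0)=R(1)=0$ and $\mathcal E[u,G,R]\le\mathcal E_0+4\rho$.

Theorem 1, with tolerance at most $\rho$, gives a solution with $\mathcal E\le\mathcal E_0+5\rho$. By (b), it has the prescribed datum, and its value at $t=1$ is the admissible datum $(u,G)(1)$.

Repeat this on each interval $[k,k+1]$, $k\ge0$, with $\rho=2^{-k}\varepsilon/20$. The concatenation is a global weak solution with $\mathcal E\le\mathcal E_0+\varepsilon/2$. By Proposition 5(iv), the deformation on each interval starts at the identity and ends at a smooth map. These deformations therefore compose to give (d).

To obtain infinitely many solutions, add $\alpha t(1-t)\mathrm{Id}$ to $R$ on the first interval, with $0\le\alpha\le\varepsilon$. This raises the subsolution energy by at most $3\alpha/8$, with equality at $t=1/2$. The tolerance in (c) is arbitrary, so the resulting solutions take infinitely many values of $\mathcal E(1/2)$. All of them satisfy $\mathcal E\le\mathcal E_0+\varepsilon$. ∎
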